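\documentclass[leqno,twoside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Ar}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\Co}{\mathcal C}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sym}{sym}

\title[The critical exponent for Sobolev isometric immersions]{The exponent $2/3$ is critical for fractional Sobolev isometric immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $s<2/3$ every $1$-Lipschitz map of a bounded planar domain into $\R^3$ is a uniform limit of isometric immersions of class $W^{1+s,2/s}$. For $s\ge2/3$ such immersions are known to be developable. Borisov's exponent $2/3$ is therefore the exact threshold between flexibility and rigidity in the scale-invariant Sobolev classes. The same flexibility holds for the Monge--Amp\`ere equation.
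\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A flat sheet cannot be bent smoothly into a small ball. Indeed, a $C^2$ isometric immersion $u$ of a planar domain into $\R^3$ is \emph{developable} \cite{HN}: its gradient is constant either near a given point, or on a segment through that point with both ends on the boundary. The theorem of Nash \cite{Nash} and Kuiper \cite{Kuiper} shows that nothing of this survives in the class $C^1$, where isometric immersions approximate every short map. It is an old problem to find the regularity at which one behaviour gives way to the other.

On the H\"older scale $C^{1,\alpha}$, rigidity for $\alpha>2/3$ goes back to Borisov \cite{Borisov}; see \cite{CDS}, and \cite{DP} for flat domains. Flexibility of surfaces was obtained for $\alpha<1/7$ in \cite{CDS}, for $\alpha<1/5$ in \cite{DIS}, and for $\alpha<1/3$ by Cao, Hirsch and Inauen \cite{CHI}. Higher dimensions are treated in \cite{CHI,Inauen,IL}. Each of the numbers $1/3$, $1/2$ and $2/3$ has been proposed as the threshold \cite{CHI,Gromov,JP}.

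On the Sobolev scale, Pakzad \cite{Pak} proved that $W^{2,2}$ isometric immersions of planar domains are developable. Liu and Pakzad \cite{LP} extended this to hypersurfaces of any dimension, and Jerrard and Pakzad \cite{JP} considered higher codimension. A flat cone belongs to $W^{1+s,p}$ whenever $sp<2$, so rigidity can only be expected for $sp\ge2$. The borderline spaces $W^{1+s,2/s}$ are invariant under the scaling $u\mapsto\rho\,u(\cdot/\rho)$. They grow as $s$ decreases, they contain $C^{1,\alpha}$ for $\alpha>s$, and $s=1$ gives $W^{2,2}$. The H\"older and Sobolev rigidity theorems for flat domains were united in the following result.

\begin{theorem}[Li, Pakzad and Schikorra \cite{LPS}]\label{t:LPS}
Let $\Omega\subset\R^2$ be open and $2/3\le s<1$. Every isometric immersion $u\in W^{1+s,2/s}_{\rm loc}(\Omega,\R^3)$ is of class $C^1$ and developable.
\end{theorem}

Related rigidity theorems can be found in \cite{NN}. It is tempting to regard $2/3$ as a limitation of the method, since the Jacobians in the Gauss equation make sense as distributions down to $s=1/2$, while the H\"older constructions just quoted give counterexamples only for $s<1/3$. Our main result shows that $2/3$ is the true threshold.

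\begin{theorem}\label{t:main}
Let $0<s<2/3$ and $p=2/s$. There is $\sigma\in(s,1)$ with the following property. If $\Omega\subset\R^2$ is bounded, then every $1$-Lipschitz map $\bar u:\Omega\to\R^3$ is the uniform limit on $\Omega$ of isometric immersions $u\in W^{1+\sigma,p}_{\rm loc}(\R^2,\R^3)$.
\end{theorem}

These immersions belong to $W^{1+s,2/s}_{\rm loc}\cap C^{1,\sigma-s}_{\rm loc}$. An immersion close to a constant map cannot be developable, so the two theorems together settle the question for every $s$.

\begin{corollary}\label{c:main}
Let $\Omega\subset\R^2$ be a bounded convex domain and $0<s<1$. If $s\ge2/3$, all isometric immersions in $W^{1+s,2/s}(\Omega,\R^3)$ are developable. If $s<2/3$, they are uniformly dense in the set of short maps.
\end{corollary}

Our second result concerns very weak solutions of the Monge--Amp\`ere equation, in the sense of \cite{LewPak}:
\begin{equation}\label{e:MA}
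\Det\nabla^2v:=-\tfrac12\curl\curl(\nabla v\otimes\nabla v)=f .
\end{equation}

\begin{theorem}\label{t:MA}
Let $s,p,\sigma$ be as in Theorem \ref{t:main}, let $f\in C^\infty(\R^2)$, and let $\Omega\subset\R^2$ be a bounded Lipschitz domain. The solutions $v\in W^{1+\sigma,p}(\Omega)$ of \eqref{e:MA} are dense in $C^0(\overline\Omega)$.
\end{theorem}

For $f=0$ this is again sharp, by the corresponding rigidity theorem of \cite{LPS}.

\begin{remark}
Taking products with $\R^{n-2}$ gives non-developable isometric immersions $\R^n\to\R^{n+1}$ of the same regularity, in the setting of \cite{LP}. We do not treat curved metrics. Nor do we determine the H\"older threshold: our H\"older exponent $\sigma-s$ is very small. Theorem \ref{t:main} does show that a proof of rigidity in $C^{1,\alpha}$ for some $\alpha<2/3$ has to use more than the embedding of this space in the classes $W^{1+s,2/s}$, $s<\alpha$.
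\end{remark}

The proof exploits scale invariance. Suppose that a region where the gradient still has to oscillate by $\varepsilon$ can be replaced by smaller regions with oscillations $\varepsilon_i$, where $\sum\varepsilon_i^p\le\varepsilon^p/2$. Then iteration converges, however small the new regions are. We first pass to a piecewise affine map, as in the work of Brehm \cite{Brehm} and Burago and Zalgaller \cite{BZ}. Its creases are rounded in the manner of Conti and Maggi \cite{CM}. A ridge of aspect ratio $\theta$ contributes $\theta^{p-3}$ to the sum, which is small when $p>3$.

The main difficulty lies in the vertices. We break a vertex of strength one into about $\varepsilon^{-3}$ vertices of strength $\varepsilon$, and this again requires $p>3$. The cubic count is that of the Dehn function of the Heisenberg group, which underlies the construction by Wenger and Young \cite{WY} of horizontal maps with H\"older exponents below $2/3$. Their maps are not gradients, whereas our filling must be realized by the creases of a graph. We obtain it from a control system whose elementary move bends a single crease.

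Section \ref{s:prelim} sets up the notation. Vertices are split in Section \ref{s:split} and smoothed in Section \ref{s:smooth}. Section \ref{s:density} contains the iteration and the proofs of the theorems. The proof of the technical Lemma \ref{l:tree} is given in the Appendix.

\section{Preliminaries}\label{s:prelim}

The exponent $p>3$ is fixed throughout. We write $x^\perp$ for the rotation of $x$ by $\pi/2$, and use the operator norm for matrices.

\subsection{Pairs}
A \emph{pair} is a locally Lipschitz map $Z=(v,w)$ from a planar set to $\R\times\R^2$. Its \emph{strain} is
\[
e(Z)=\nabla v\otimes\nabla v+2\sym\nabla w .
\]
If $e(Z)=A$, then $\Det\nabla^2v=-\frac12\curl\curl A$. We shall see in Section \ref{s:density} that $C^1$ pairs with zero strain correspond exactly to isometric immersions. The strain is unchanged by the \emph{motions}
\[
(v,w)\mapsto\big(v+\xi\cdot x+c,\ w-v\xi-\tfrac12(\xi\cdot x)\xi+R(x)\big),
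\]
where $\xi\in\R^2$, $c\in\R$ and $\sym\nabla R=0$. It is multiplied by $a^2$ under the \emph{scaling} $(v,w)\mapsto\rho\,(av,a^2w)(\cdot/\rho)$.

On a fixed square or disc, the inequalities of Korn and Morrey give
\begin{equation}\label{e:korn}
\inf_{\sym\nabla R=0}\|w-R\|_\infty\le C\|\sym\nabla w\|_\infty .
\end{equation}
If $\chi$ is a fixed cut-off function, $\nabla v_1,\nabla v_2$ are bounded, and $Z=\chi Z_1+(1-\chi)Z_2$, then
\begin{equation}\label{e:glue}
|e(Z)-\chi e(Z_1)-(1-\chi)e(Z_2)|\le C\big(\|v_1-v_2\|_{C^1}+\|w_1-w_2\|_\infty\big).
\end{equation}

For two points $x,x'$ carrying values $(v,w)$ and $(v',w')$ we put
\[
S(x,x')=2(w-w')\cdot(x-x')+(v-v')^2 ,
\]
and we call them \emph{taut} if $S(x,x')=0$. This quantity is invariant under motions. For an affine pair it equals $e(Z)(x-x')\cdot(x-x')$. An \emph{origami} is a continuous pair with zero strain that is affine on each of finitely many convex polygons, possibly unbounded, covering its domain. Along a segment $[x,x']$ with direction $t$, an origami satisfies
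\begin{equation}\label{e:taut}
S(x,x')=(v-v')^2-|x-x'|\int_{[x,x']}(\partial_tv)^2 .
\end{equation}
Hence $v$ is affine on the segment if its ends are taut.

\subsection{Cones}
A \emph{cone} $V$ consists of rays $e_j=(\cos\beta_j,\sin\beta_j)$, $j\in\mathbb Z/m\mathbb Z$, in counterclockwise order with angles $\alpha_j=\beta_{j+1}-\beta_j\in(0,\pi)$, together with numbers $c_j$. Let $v_V$ be the continuous function which is linear between $e_j$ and $e_{j+1}$, with gradient $q_j$, and satisfies $v_V(e_j)=c_j$. The \emph{amplitude} $|V|$ is the diameter of the set $\{q_j\}$. We have $q_j-q_{j-1}=J_je_j^\perp$, with the \emph{jump}
\begin{equation}\label{e:jump}
J_j=\frac{c_{j+1}}{\sin\alpha_j}+\frac{c_{j-1}}{\sin\alpha_{j-1}}-c_j(\cot\alpha_j+\cot\alpha_{j-1}).
\end{equation}
Rays with zero jump may be inserted at will. The signed area of the polygon $(q_j)$ is
\begin{equation}\label{e:area}
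\Ar(V)=\frac12\sum_jq_{j-1}^\perp\cdot q_j=\frac12\sum_jc_jJ_j=\frac12\int_0^{2\pi}(h^2-h'^2)\,d\beta,
\end{equation}
where $h$ is the restriction of $v_V$ to the unit circle. It does not change when a linear function is added to $v_V$.

We call $V$ \emph{flat} if $\Ar(V)=0$. In this case there is a homogeneous origami $Z_V=(v_V,w_V)$, given in the $j$-th sector by
\begin{equation}\label{e:wV}
w_V(x)=-\tfrac12(q_j\cdot x)q_j+\omega_jx^\perp,\qquad\omega_j-\omega_{j-1}=\tfrac12c_jJ_j .
\end{equation}
The same rule shows that a piecewise affine function on $\R^2$ is the first component of an origami if and only if its cones at all vertices are flat. For an arbitrary cone, mollification shows that $\Det\nabla^2v_V=\Ar(V)\delta_0$. Therefore, for every Lipschitz $w$,
\begin{equation}\label{e:areabound}
|\Ar(V)|\le C\|e(v_V,w)\|_{L^\infty(B_1)} .
\end{equation}

\subsection{Tame balls}
Let $v$ and $a>0$ be smooth. A ball $B(x,\rho)$ is \emph{tame} if $\rho(|\nabla^2v|+|\nabla a|)\le a$ on $B(x,2\rho)$. The \emph{weight} $\W(E)$ of a bounded set $E$ is the infimum of $\sum\sup_Ba^p$ over all finite covers of $E$ by tame balls $B$. It is invariant under dilations.

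\begin{lemma}\label{l:count}
Let $0<\theta<1$. Suppose that on $B(x,2d)$ we have $|\nabla a|\le Ca/d$ and $|\nabla^2v|\le Ca/(\theta^2d)$, and that $|\nabla^2v|\le Ca/(\theta d)$ outside the $C\theta d$-neighborhood of at most $C$ lines. Then $\W(B(x,d))\le C'\theta^{-3}a(x)^p$, where $C'$ depends only on $C$ and $p$.
\end{lemma}

\begin{proof}
Use $O(\theta^{-3})$ balls of radius $c\theta^2d$ near the lines, and $O(\theta^{-2})$ balls of radius $c\theta d$ elsewhere.
\end{proof}

\section{Splitting of cones}\label{s:split}

\subsection{Moves}
We use $(\beta_j,c_j)$ as coordinates on the set of cones with $m$ rays. Let $n_j=\frac12(q_{j-1}+q_j)\cdot e_j^\perp$. From \eqref{e:jump} and \eqref{e:area} we get $\partial\Ar/\partial c_j=J_j$ and $\partial\Ar/\partial\beta_j=\frac12(|q_{j-1}|^2-|q_j|^2)=-J_jn_j$. The vector fields
\[
X_j=\partial_{\beta_j}+n_j\partial_{c_j}
\]
therefore preserve $\Ar$. Differentiating the relations $q_j\cdot e_j=c_j$ and $q_j\cdot e_{j+1}=c_{j+1}$ gives
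\begin{equation}\label{e:Xq}
X_jq_j=\frac{J_j}{2\sin\alpha_j}\,e_{j+1}^\perp,\qquad X_jq_{j-1}=\frac{J_j}{2\sin\alpha_{j-1}}\,e_{j-1}^\perp .
\end{equation}
The other gradients are constant along $X_j$. It follows that
\begin{equation}\label{e:bracket}
[X_j,X_{j+1}]=\frac{J_j\partial_{c_{j+1}}-J_{j+1}\partial_{c_j}}{4\sin\alpha_j}.
\end{equation}

A \emph{move} takes a flat cone $V$ to a cone $V'$ on the same integral curve of some $X_j$. Thus $V'$ is flat and differs from $V$ only in one ray $e_j'$ and its value $c_j'$. Moves commute with multiplying $v_V$ by a constant and with adding linear functions to it.

A move has the following geometric meaning. Let $P=e_j'$, and let $\Sigma$ be the sector from $e_{j-1}$ to $e_{j+1}$ that contains $e_j$. Put
\begin{equation}\label{e:Y}
v(x)=\begin{cases}v_{V'}(P)+v_V(x-P)&\text{for }x\in P+\Sigma,\\ v_{V'}(x)&\text{otherwise.}\end{cases}
\end{equation}
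This function is continuous because $c_{j\pm1}$ are the same for both cones, and $v-v_V$ is bounded. It has two vertices. At $0$ its cone is $V'$. At $P$ it has a cone $W$ with rays $e_{j-1},e_j,e_{j+1},-e_j'$ and gradients $q_{j-1},q_j,q_j',q_{j-1}'$. We call $W$ the \emph{side cone} of the move. Since $\Ar(W)=\Ar(V)-\Ar(V')=0$, the function \eqref{e:Y} is the first component of an origami.

\begin{definition}
A flat cone \emph{splits into} a finite list of flat cones if the list can be obtained from it by repeating two operations: inserting a ray with zero jump in a cone, and replacing a cone $V$ by the two cones $V',W$ of a move.
\end{definition}

The purpose of this section is to prove the following.

\begin{proposition}\label{p:split}
For every flat cone $V$ there is $\gamma>0$ such that, for every $\eta>0$, the cone $V$ splits into cones $V_1,\dots,V_n$ with all angles at least $\gamma$ and $\sum_i|V_i|^p\le\eta$.
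\end{proposition}

\subsection{Controllability}
We consider two situations.
\begin{itemize}
\item[(A)] All rays may be moved, and all jumps are nonzero.
\item[(B)] Three consecutive rays may be moved, and the middle one has nonzero jump.
\end{itemize}
In case (B), a \emph{configuration} consists of these three rays and their two fixed neighbors, with their values. The moves and the variation of $\Ar$ depend on nothing else. In case (A), a configuration is the whole cone.

\begin{lemma}\label{l:chow}
Let $\mathcal K$ be a compact set of configurations of type {\rm(A)} or {\rm(B)}, and let $\mathcal U$ be a neighborhood of $\mathcal K$. There are $\eta_0>0$ and $n_0$ with the following property. Every configuration in $\mathcal K$ can be joined, by at most $n_0$ moves within $\mathcal U$, to every configuration at distance at most $\eta_0$ from it that has the same fixed rays and values and the same area.
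\end{lemma}

\begin{proof}
By \eqref{e:bracket}, the available fields $X_j$ and the brackets of consecutive ones span the tangent space to the level set of $\Ar$ in the free variables. We use the Chow--Rashevskii theorem in the following form \cite[Chapter 3]{ABB}: at a point $z$ where the brackets span, some composition $\Phi_{t}(z)$ of flows of the given fields is a submersion in the flow times $t$ at an arbitrarily small $t=t^0$.

The map $t\mapsto\Phi_{t^0}^{-1}\Phi_t(z')$ sends $t^0$ to $z'$. For $z'$ near $z$ it is a submersion at $t^0$ into the level set through $z'$, and it depends smoothly on $z'$, including the fixed variables. By the implicit function theorem its image contains a neighborhood of $z'$ of uniform size in that level set. The compactness of $\mathcal K$ concludes the proof.
\end{proof}

\subsection{Thin cones}
The side cone of a move by a small angle $\delta$ has amplitude of order one, but its polygon is a bow tie of width $\delta$. We shorten the bow tie from one end. The area removed in this way is stored in a loop of size at most $\sqrt\delta$, which travels with that end.

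\begin{lemma}\label{l:thin}
Let $V$ range over a compact set of flat cones with $J_j\ne0$. There are $C,\gamma>0$ such that the side cone $W$ of a move of $e_j$ by a sufficiently small angle $\pm\delta$ splits into cones $W_i$ with all angles at least $\gamma$ and
\[
\sum_i|W_i|^p\le C\delta^{(p-1)/2}.
\]
\end{lemma}

\begin{proof}
After changing the sign of $v$ and reflecting the plane if necessary, we may assume that $J:=J_j>0$ and $\beta_j'=\beta_j-\delta$. Write $f=e_{j+1}$ and $\alpha=\alpha_j$. The neighbors of $f$ in $W$ are $e_j$ and $-e_j'$, at angles $\alpha$ and $\alpha'=\pi-\alpha-\delta$ from it. By \eqref{e:Xq}, their jumps are $J+O(\delta)$, the jump at $e_{j-1}$ is $O(\delta)$, and the jump at $f$ is
\[
g(0)=-\frac{\delta J}{2\sin\alpha}+O(\delta^2).
\]

\textbf{Step 1.} Lower the value at $f$ by $t\ge0$. By \eqref{e:jump}, the jumps at the two neighbors decrease by $t/\sin\alpha$ and $t/\sin\alpha'$, and the jump at $f$ becomes $g(t)=g(0)+t(\cot\alpha+\cot\alpha')$. Here $\cot\alpha+\cot\alpha'=\delta/\sin^2\alpha+O(\delta^2)$. The area $\Ar(t)$ of the new cone satisfies $\Ar(0)=0$ and $\Ar'=-g$. Hence, for bounded $t$,
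\[
\Ar(t)=\frac{\delta t}{2\sin^2\alpha}\big(J\sin\alpha-t+O(\delta)\big).
\]
Put $t_*=J\sin\alpha-C\delta$, with $C$ large. Then $0<\Ar(t)\le C\delta$ for $0<t\le t_*$, and at $t=t_*$ all four jumps are $O(\delta)$.

\textbf{Step 2.} Fix a small angle $\gamma_0$, independent of $\delta$. Insert two rays $f^\pm$ with zero jump at angle $\gamma_0$ on either side of $f$, and then add $b$ to the value at $f$. The area becomes $\Ar(t)+bg(t)-b^2\cot\gamma_0$. It vanishes for
\[
b(t)=\frac{g(t)+\rho(t)}{2\cot\gamma_0},\qquad\rho(t)=\big(g(t)^2+4\Ar(t)\cot\gamma_0\big)^{1/2}.
\]
Let $W(t)$ be the resulting flat cone with six rays. Since $b(0)=0$, we have $W(0)=W$. The jump of $W(t)$ at $f$ is $-\rho(t)$, and the jumps at $f^\pm$ are $b/\sin\gamma_0=O(\rho)$. Moreover $0<\rho\le C\sqrt\delta$ on $[0,t_*]$, and $|W(t_*)|\le C\sqrt\delta$. From $\rho\rho'=g(g'-2\cot\gamma_0)$ and $|g|\le\rho$ we see that $|\rho'|+|b'|\le C$. Thus the values of $W(t)$ are uniformly Lipschitz in $t$.

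\textbf{Step 3.} Let $f^-,f,f^+$ be the movable rays. Subtract from $W(t)$ the linear function that it equals between $f^-$ and $f$, and divide by $\rho(t)$. The resulting configurations have middle jump $-1$ and bounded values. So they lie in a compact set of type (B) which is independent of $t$ and $\delta$.

By Lemma \ref{l:chow} there is $c>0$ such that $W(t)$ can be joined to $W(t')$ by at most $n_0$ moves whenever $t\le t'\le\min\{t+c\rho(t),t_*\}$. The side cones of these moves have amplitude at most $C\rho(t)$, and their angles are bounded below. Set $t_0=0$ and $t_{i+1}=\min\{t_i+c\rho(t_i),t_*\}$. This sequence reaches $t_*$ after finitely many steps, and $\sum\rho(t_i)\le C$. We have split $W$ into $W(t_*)$ and side cones whose amplitudes contribute at most
\[
C\sum_i\rho(t_i)^p\le C\delta^{(p-1)/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:split}]
There is nothing to prove if all jumps vanish. If $J_j\ne0$ and $J_{j+1}=0$, then by \eqref{e:Xq} a short move of $e_j$ makes $J_{j+1}$ nonzero and keeps the nonzero jumps nonzero. So finitely many moves lead to a cone $V_0$ of type (A).

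The cones $\lambda V_0$, $\frac12\le\lambda\le1$, obtained by multiplying the values by $\lambda$, are flat and of type (A). By Lemma \ref{l:chow} we can join $V_0$ to $\frac12V_0$ by moves within this type. Rescaled copies of the same moves join $V_0$ to $2^{-l}V_0$ for any $l$. Choose $l$ with $|2^{-l}V_0|^p\le\eta/2$.

We now have finitely many moves from $V$ to $2^{-l}V_0$, and in each of them the moving ray has nonzero jump. Subdivide them into $O(1/\delta)$ moves by angles at most $\delta$, and apply Lemma \ref{l:thin} to all side cones. Their total contribution is $O(\delta^{(p-3)/2})$, which is less than $\eta/2$ for small $\delta$. The lower bound for the angles depends neither on $l$ nor on $\delta$.
\end{proof}

\section{Smoothing of cones}\label{s:smooth}

\subsection{Ridges}
Suppose that in Cartesian coordinates $(y,t)$, and after a motion, a pair has first component $g(y)$ in a region around the $t$-axis. Let $G(y,t)$ be smooth, equal to $g(y)$ for $|y|\ge b(t)$, and such that
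\begin{equation}\label{e:length}
\int\big((\partial_yG)^2-g'^2\big)\,dy=0\quad\text{for all }t.
\end{equation}
Replace $g$ by $G$, and add to $w$ the field with components
\begin{equation}\label{e:corr}
w_1=-\frac12\int_{-\infty}^y\big((\partial_yG)^2-g'^2\big),\qquad w_2=-\int_{-\infty}^y\big(\partial_yG\,\partial_tG+\partial_tw_1\big).
\end{equation}
This changes only the $tt$-component of the strain, by $(\partial_tG)^2+2\partial_tw_2$. Both $w_1$ and $w_2$ vanish for $y\le-b$. For $y\ge b$ we have $w_1=0$, and $w_2$ depends only on $t$. If $g$ and $G$ are even in $y$, then $w_2=0$ there too.

Fix an even mollifier $\phi\ge0$ supported in $[-\frac14,\frac14]$. Fix also an even smooth function $\psi$, compactly supported in $\{\frac12<|y|<1\}$, with $\int\psi'^2=\int(1-(\phi*\operatorname{sgn})^2)$. Put $F=\phi*|\cdot|+\psi$. Then $F(y)=|y|$ for $|y|\ge1$, and $\int(F'^2-1)=0$.

To \emph{round} a crease of jump $J$ with width $b(t)$ means to apply this procedure with
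\[
g=\tfrac J2|y|,\qquad G=\tfrac J2\,b\,F(y/b).
\]
The pair is changed only for $|y|\le b$. If $|b'|+b|b''|\le C$, then $|\nabla^2G|\le C|J|/b$, and the strain changes by $O\big(J^2(b'^2+b|b''|)\big)$.

Let $V$ be a flat cone with angles at least $\gamma$. Let $\vartheta:(0,\infty)\to(0,\gamma/10]$ be smooth, with $|(t\partial_t)^l\log\vartheta|\le1$ for $l=1,2$. We denote by $Z_V^\vartheta$ the pair obtained from $Z_V$ by rounding each ray with width $t\vartheta(t)$. Its Hessian vanishes outside the ridges, and
\begin{equation}\label{e:ridge}
|e(Z_V^\vartheta)|\le C|V|^2\vartheta(|x|)^2,\qquad|\nabla^2v|\le\frac{C|V|}{\vartheta(|x|)\,|x|}.
\end{equation}

The next lemma realizes a splitting by a pair with small strain.

\begin{lemma}\label{l:tree}
Suppose that $V$ splits into $V_1,\dots,V_n$. There is $C_*$ such that for every small constant $\theta>0$ there are disjoint balls $B(P_i,\theta^{C_*})\subset B_1$, a union $L$ of at most $C_*$ lines, and a pair $Z=(v,w)$ on $\R^2$ with $v$ smooth away from the points $P_i$, with the following properties.
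\begin{enumerate}
\item $Z=Z_V^\theta$ outside $B_1$. In $B(P_i,\theta^{C_*})$, it equals $Z_{V_i}^\theta(\cdot-P_i)$ up to a motion.
\item $|\nabla v|\le C_*$ and $|e(Z)|\le C_*\theta^2$.
\item With $d(x)=\min_i|x-P_i|$, we have $|\nabla^2v|\le C_*/(\theta d)$ everywhere, and $|\nabla^2v|\le C_*\theta/d$ where $\dist(x,L)\ge C_*\theta d$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{s:app}.

\subsection{Removing a vertex}
We now replace a cone by a smooth pair of small weight, whose strain is close to a negative multiple of the identity.

\begin{proposition}\label{p:vertex}
Let $N\ge1$ and $0<\tau<1$, and let $K$ be sufficiently large in terms of $N$ and $\tau$. There is $C_0$, and for every small $\theta_0$ there is $C_1$, such that the following holds. For each flat cone $V$ with $|q_j|\le N$ and angles in $[1/N,\pi-1/N]$ there are a pair $Z=(v,w)$ and a function $a>0$ on $\R^2$, with $v$ and $a$ smooth, such that
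\begin{enumerate}
\item $Z=Z_V^{\theta_0}-(0,\frac12K\theta_0^2x)$ and $a^2=K\theta_0^2$ outside $B_1$;
\item $|e(Z)+a^2I|\le\frac34\tau a^2$;
\item $a\le C_0\theta_0$ and $\W(B_2)\le C_0\theta_0^{p-3}$;
\item $a^{-1}+|\nabla a|+|\nabla v|+|\nabla^2v|\le C_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
In Steps 1--3 the cone $V$ is fixed. Take $\gamma$ and a splitting from Proposition \ref{p:split}, and the pair $Z$ from Lemma \ref{l:tree}. We choose $\eta$ small in terms of $\gamma$ and $\theta_0$, and then $\theta$ small. Constants $C_\gamma$ may depend on $\gamma$, and constants $C_*$ on the splitting. None of them depends on $\theta$.

\textbf{Step 1.} We widen the ridges towards infinity and towards the points $P_i$. Choose monotone functions $\vartheta_0,\dots,\vartheta_n$ with $|(t\partial_t)^l\log\vartheta_i|\le\tau/8$ for $l=1,2$, as follows. The function $\vartheta_0$ equals $\theta$ for $t\le2$ and increases to $\theta_0$. For $i\ge1$, the function $\vartheta_i$ equals $\theta$ for $t\ge\frac12\theta^{C_*}$ and equals $\gamma/10$ for $t\le\rho_i$. In each transition we take $|t\partial_t\log\vartheta_i|=\tau/8$, except on a bounded number of dyadic intervals at its ends.

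Replace $Z_V^\theta$ by $Z_V^{\vartheta_0}$ outside $B_1$, and $Z_{V_i}^\theta$ by $Z_{V_i}^{\vartheta_i}$ near $P_i$. In $B(P_i,\rho_i)$, apply a motion after which $Z(P_i)=0$, $|\nabla v|\le C_\gamma|V_i|$ and $|\nabla w|\le C_\gamma|V_i|^2$. Multiply the pair by a cut-off function that vanishes near $P_i$ and equals one outside this ball, and undo the motion. Now $v$ is smooth.

Put $P_0=0$, $K_0=K$, and $K_i=C_\gamma|V_i|^2$ with $C_\gamma$ large. By \eqref{e:ridge}, the strain in the $i$-th modified region is at most $\frac\tau4K_i\vartheta_i(|x-P_i|)^2$. Choose $K_*\ge\max K_i$ so large that the strain elsewhere is at most $\frac\tau4K_*\theta^2$.

\textbf{Step 2.} We add a contraction. Let $k_i(x)=K_i\big(\vartheta_i(|x-P_i|)^2-\theta^2\big)$. These functions have disjoint supports. Set
\[
a^2=K_*\theta^2+\sum_ik_i,
\]
and subtract $\frac12K_*\theta^2x+\frac12\sum_ik_i(x)(x-P_i)$ from $w$. In the $i$-th region we have $a^2\ge K_i\vartheta_i^2$, and so $|x-P_i||\nabla k_i|\le\frac\tau4a^2$. The contraction therefore changes the strain by $-a^2I$, up to an error of at most $\frac\tau4a^2$. Hence $|e(Z)+a^2I|\le\frac\tau2a^2$. Also $a\le C_0\theta_0$ if $\eta$ and $\theta$ are small.

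\textbf{Step 3.} We estimate the weight by Lemma \ref{l:count}. The unmodified region is covered by $O(|\log\theta|)$ balls of radius $d/10$. By Lemma \ref{l:tree}(3), its weight is at most $C_*\theta^{p-3}|\log\theta|$.

In the $i$-th region, $a$ is at least $\vartheta_i$ times the amplitude of the cone. So by \eqref{e:ridge} each dyadic annulus has weight at most a constant times
\[
\vartheta_i^{-3}a^p\le C\big(K_i^{p/2}\vartheta_i^{p-3}+K_*^{p/2}\theta^{p-3}\big).
\]
The constant depends on $\gamma$ if $i\ge1$, and only on $N$ if $i=0$. The ball $B(P_i,\rho_i)$ satisfies the same bound. Since $p>3$, the first terms form a convergent geometric series. Let $R$ be comparable to the radius at which $\vartheta_0$ reaches $\theta_0$. Then
\[
\W(B_R)\le C\theta_0^{p-3}+C_\gamma\eta+C_*\theta^{p-3}|\log\theta|\le C_0\theta_0^{p-3}.
\]

\textbf{Step 4.} After a dilation we have $Z=Z_V^{\theta_0}-(0,\frac12a^2x)$ outside $B_{1/4}$, with $a^2=K\theta_0^2+(K_*-K)\theta^2$ there. Let $\tilde V$ be a flat cone close to $V$, with the same number of rays. On the annulus $B_1\setminus B_{1/2}$, interpolate between $(Z,a)$ and the data prescribed in (1) for $\tilde V$. If $\theta$ is small and $\tilde V$ is close enough to $V$, then (2) follows from \eqref{e:glue}, and (3) persists with a larger $C_0$.

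Thus one construction serves a whole neighborhood of $V$. The cones in the statement form a compact set, so finitely many constructions suffice. This gives the uniform bound (4).
\end{proof}

\section{Density: Proof of Theorems \ref{t:main} and \ref{t:MA}}\label{s:density}

\subsection{Reduction to one stage}
Let $\T$ be a square torus with integer side length, and let $A$ be a smooth symmetric matrix field on $\T$. A pair on $\R^2$ is \emph{periodic} if $v$ and $\nabla w$ descend to $\T$. We call $(Z,a)$ \emph{$\tau$-admissible} if $Z$ is periodic, $v$ and $a:\T\to(0,1]$ are smooth, and
\[
|e(Z)-A+a^2I|\le\tau a^2\quad\text{a.e.}
\]
Given $M\ge1$, we define the \emph{scale} and the \emph{cost} of $(Z,a)$ by
\begin{equation}\label{e:scale}
r(x)=\inf_{x'}\Big(|x-x'|+\frac{a}{M+|\nabla^2v|+|\nabla a|}(x')\Big),\qquad\Co=\int_\T\frac{a^p}{r^2}\,dx .
\end{equation}
The function $r$ is positive and $1$-Lipschitz, and $M+|\nabla^2v|+|\nabla a|\le a/r$. On a tame ball of radius $\rho$ we have $r^{-2}\le C(\rho^{-2}+M^2a^{-2})$. Hence
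\begin{equation}\label{e:costweight}
\Co\le C\,\W(\T)+CM^2\int_\T a^{p-2}.
\end{equation}

Both theorems follow from the next proposition.

\begin{proposition}\label{p:stage}
There are $\tau$ and $C_2$ depending only on $p$, and $M$ depending on $p$ and $A$, with the following property. For every $\tau$-admissible $(Z,a)$ there is a $\tau$-admissible $(Z',a')$ such that $Z'-Z$ descends to $\T$ and
\begin{gather*}
a'\le a/2,\qquad r'\ge r/C_2,\qquad\Co'\le\Co/2,\\
|v'-v|+|\nabla(v'-v)|+r|\nabla^2(v'-v)|\le C_2a .
\end{gather*}
\end{proposition}

Before proving it we derive the main results. Choose $\sigma\in(2/p,1)$ with $C_2^{\sigma p-2}<2$.

\begin{corollary}\label{c:pairs}
Every smooth periodic pair $\bar Z$ with $e(\bar Z)<A$ is a uniform limit of pairs $Z$ with $Z-\bar Z\in W^{1+\sigma,p}(\T)$ and $e(Z)=A$.
\end{corollary}

\begin{proof}
\textbf{Step 1.} For a small constant $a_0$, Nash's decomposition \cite{Nash} gives a finite sum $A-e(\bar Z)-a_0^2I=\sum b_i^2\xi_i\otimes\xi_i$. Here the $b_i$ are smooth and the $\xi_i$ are frequencies of $\T$. The number of terms and the sizes $|b_i\xi_i|$ can be bounded independently of $a_0$. As in \cite{LewPak}, the corrugation
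\begin{gather*}
v\mapsto v+\frac{\sqrt2\,b}{\lambda}\sin(\lambda\xi\cdot x),\\
w\mapsto w-\frac{\sqrt2\,b}{\lambda}\sin(\lambda\xi\cdot x)\nabla v-\frac{b^2}{4\lambda}\sin(2\lambda\xi\cdot x)\,\xi
\end{gather*}
adds $b^2\xi\otimes\xi+O(1/\lambda)$ to the strain. Applying it successively with large integers $\lambda$, we obtain a $\tau$-admissible $(Z_0,a_0)$. The pair $Z_0$ is as close to $\bar Z$ as we like, and $\|\nabla v_0\|_\infty$ is bounded independently of $a_0$.

\textbf{Step 2.} Iterate Proposition \ref{p:stage} to get $(Z_j,a_j)$, and let $g=\nabla(v_{j+1}-v_j)$. In the Gagliardo seminorm of $g$, use $|\nabla g|\le C_2a_j/r_j$ when $|x-x'|<r_j(x)/2$. For the other pairs of points use $|g|\le C_2a_j$, noting that then also $|x-x'|\ge r_j(x')/3$. This gives
\[
\|g\|_{W^{\sigma,p}}^p\le C\int_\T\frac{a_j^p}{r_j^{\sigma p}}\le C\Big(\frac{C_2^{\,j}}{\min r_0}\Big)^{\sigma p-2}2^{-j}\Co_0 .
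\]
So $v_j$ converges in $W^{1+\sigma,p}$, and the limit satisfies $\|v-v_0\|_{C^1}\le Ca_0$.

\textbf{Step 3.} Since $e(Z_j)\to A$ uniformly, $\sym\nabla w_j$ converges uniformly. By Korn's inequality on $\T$, after adjusting constants, $w_j$ converges to some $w$ with $\|w-w_0\|_\infty\le Ca_0$, and $e(v,w)=A$. Because $\sigma p>2$, the field $2\sym\nabla w=A-\nabla v\otimes\nabla v$ belongs to $W^{\sigma,p}$. So does $\nabla w$, which is obtained from it by singular integrals. Finally let $a_0\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:MA}]
It is enough to approximate a smooth function $\bar v$, which we may take periodic on a large torus. Choose a smooth periodic $A=gI$ with $-\frac12\Delta g=f$ near $\overline\Omega$. Apply Corollary \ref{c:pairs} to $(\bar v,-\Lambda x)$ with $\Lambda$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We use an exact change of variables, of the kind familiar from Minty's parametrization of monotone maps \cite{Minty}. To a pair $Z$ associate
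\begin{equation}\label{e:minty}
X=x-\tfrac12w,\qquad U=(x+\tfrac12w,\,v).
\end{equation}
Then
\[
\nabla U^T\nabla U-\nabla X^T\nabla X=e(Z).
\]

By scaling, Kirszbraun's theorem and mollification, we may assume that $\bar u=(\bar u_h,\bar u_3)$ is smooth and compactly supported on $\R^2$, with Lipschitz constant less than one. We then periodize it on a large torus. The map $X\mapsto x=\frac12(X+\bar u_h(X))$ is a diffeomorphism of $\R^2$. Define $\bar v(x)=\bar u_3(X)$ and $\bar w(x)=\bar u_h(X)-X$. This is a smooth periodic pair with $e(\bar Z)<0$, and $\bar w+2x$ is bounded. Its maps \eqref{e:minty} satisfy $\bar U=\bar u\circ\bar X$.

Let $Z$ be given by Corollary \ref{c:pairs} with $A=0$. It is of class $C^1$. If $\nabla X\xi=0$ at some point, then $\nabla U\xi=0$ there, and adding the two maps in \eqref{e:minty} gives $\xi=0$. Thus $X$ is a local diffeomorphism. It is proper, because $X-2x$ is bounded, so it is a diffeomorphism of $\R^2$.

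Consequently $u=U\circ X^{-1}$ is an isometric immersion, and
\[
\|u-\bar u\|_\infty\le\|U-\bar U\|_\infty+\|X-\bar X\|_\infty
\]
is as small as we like. Finally $\nabla u=(\nabla U\,(\nabla X)^{-1})\circ X^{-1}$ belongs to $W^{\sigma,p}_{\rm loc}$. Indeed, continuous functions in this space are stable under smooth operations and $C^1$ changes of variables.
\end{proof}

\subsection{Filling a square}
It remains to prove Proposition \ref{p:stage}. We need origami with prescribed boundary values and with uniformly bounded geometry.

Let $Q$ be the unit square. Its corners and some of the midpoints of its sides are declared to be \emph{nodes}. The segments between consecutive nodes are \emph{edges}. Each edge is oriented in the positive direction of a coordinate axis, which also fixes its normal.

A \emph{datum} consists of a value in $\R\times\R^2$ at every node, and two numbers $(\lambda_E,\mu_E)$ for every edge. If $E=[P,P']$ and $S(P,P')<0$, the \emph{peak} of $E$ is the point $(1-\lambda_E)P+\lambda_EP'$, with the unique value such that:
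\begin{itemize}
\item the peak is taut with both $P$ and $P'$;
\item its $v$-component exceeds the linear interpolation of the values at $P,P'$ by $\big(-\lambda_E(1-\lambda_E)S(P,P')\big)^{1/2}$;
\item the normal component of $w$ exceeds the linear interpolation by $\mu_E$.
\end{itemize}
Nodes and peaks are the \emph{marked points}.

The \emph{reference datum} has the value $(0,-P/2)$ at each node $P$, and $(\lambda_E,\mu_E)=(\frac12,0)$. For it, $w=-x/2$ at all marked points, and $v=|E|/2$ at the peaks. The closed disc with diameter $E$ contains no further node, and two peaks of different heights are more than $1/4$ apart. Hence $S<0$ for any two marked points that are not consecutive. We consider only data in a small neighborhood $\mathcal D$ of the reference datum, where this remains true.

An \emph{$N$-filling} of a datum is an origami on $Q$ which takes the given values at the marked points, has $|\nabla Z|\le N$, and is affine on the triangles of a triangulation with the following properties. Each triangle contains a disc of radius $1/N$, and the boundary vertices are exactly the marked points. A datum is \emph{good} if, for some $N$, all data in a neighborhood of it have $N$-fillings.

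\begin{lemma}\label{l:fill}
The good data form an open dense subset of $\mathcal D$.
\end{lemma}

\begin{proof}
The data with an $N$-filling form a relatively closed set $\mathcal F_N$. By Baire's theorem it suffices to show that $\bigcup_N\mathcal F_N$ is comeager. We adapt Brehm's extension argument \cite{Brehm}, and insert the marked points one at a time, the nodes first.

\textbf{Step 1.} The function $v_0(x)=\big|x_2+|x_1|\big|-x_2/2$ is positive away from the origin, and by \eqref{e:area} it defines a flat cone. Let $(v_0,w_0)$ be its origami, and start with $Z=(v_0-\Lambda,w_0)$. For a marked point $P$ with its prescribed value, let $\Psi_P(x)=S(x,P)$, where $x$ carries the value $Z(x)$. Since $2w_0\cdot x+v_0^2=0$, we have
\[
\Psi_P\le-2\Lambda v_0+C|x|+C_\Lambda .
\]
Fix $\Lambda$ so large that $\Psi_P<0$ near infinity for all data in $\mathcal D$. We shall modify $Z$ only on bounded sets.

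\textbf{Step 2.} Suppose that $Z$ takes the prescribed values at the points already inserted. Let $P$ be the next point, with value $(v_P,w_P)$. Assume that
\begin{equation}\label{e:generic}
v_P\ne\ell(P)\quad\text{for each of the finitely many affine pieces $\ell$ of $v$.}
\end{equation}
As $e(Z)=0$, the function $\Psi_P$ is affine on each piece. Its affine extension from that piece has the value $(\ell(P)-v_P)^2>0$ at $P$. So on every ray from $P$ it is strictly decreasing wherever it is not positive, and it has exactly one zero. Thus $\{\Psi_P=0\}$ is a closed polygon, star-shaped about $P$. We subdivide it so that each side lies in one piece.

On each triangle formed by $P$ and a side, redefine $Z$ as the affine pair with the prescribed value at $P$ and the old values on that side. Any two vertices of the triangle are taut, so the strain vanishes. The earlier points satisfy $\Psi_P\le0$, and their values are unchanged.

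For a node, \eqref{e:generic} excludes finitely many values of $v_P$. For a peak it excludes finitely many values of $\lambda_E$, because $v_P$ is a strictly concave function of $\lambda_E$.

\textbf{Step 3.} Suppose that all marked points have been inserted. By \eqref{e:taut}, $v$ is affine between consecutive marked points. Consider the cone of $v$ at an interior point of such a segment, and subtract a linear function so that it vanishes on the line. By Wirtinger's inequality, each of the two half-planes contributes a nonpositive amount to the last integral in \eqref{e:area}, and contributes zero only if $v$ is linear there. The cone is flat, so $Z$ is locally affine on both sides of the segment.

Hence the creases inside $Q$ meet $\partial Q$ only at marked points. Completing them to a triangulation without adding vertices, we obtain an $N$-filling for some $N$.

The construction succeeds if each successive parameter avoids a closed nowhere dense set that depends on the previous ones. Since $\bigcup_N\mathcal F_N$ is a Borel set, the Kuratowski--Ulam theorem \cite[Theorem 8.41]{Kechris} shows that it is comeager.
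\end{proof}

\subsection{Proof of Proposition \ref{p:stage}}
The constants are chosen in the order $N$, $\tau$, $K$, $\kappa$, $\theta_0$, $M$. The numbers $K$ and $M$ are large, and $\tau$, $\kappa$ and $\theta_0$ are small. We write $k=K\theta_0^2$. Until the last step, $C$ and $O(\cdot)$ depend only on $N$ and $p$.

\textbf{Step 1. The mesh.} Tile $\T$ by the maximal dyadic squares $Q$ whose side satisfies $\rho_Q\le\kappa\inf_Qr$. Since $r$ is $1$-Lipschitz, $\rho_Q\ge\kappa r/4$ on $Q$, and the sides of touching squares differ by a factor at most $2$. The corners of all the squares are the nodes, and they cut the sides into edges. Let $\ell_P$ be the side of the smallest square containing the node $P$.

With a fixed finite number of colors, color the nodes and edges so that those of any one square have distinct colors. Attach to each node color a parameter $(\zeta,\zeta')\in\R\times\R^2$ near $0$, and to each edge color a parameter $(\lambda,\mu)$ near $(\frac12,0)$. After rescaling $Q$ to the unit square, define its \emph{nominal datum} by the values
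\[
\Big(\frac{\ell_P}{\rho_Q}\zeta,\ -\frac P2+\frac{\ell_P}{\rho_Q}\zeta'\Big)
\]
at the nodes, and by $(\lambda,|E|\mu)$ on the edges.

Only finitely many patterns of nodes, colors and ratios $\ell_P/\rho_Q$ can occur. For each pattern, the nominal datum is a surjective affine function of the parameters. By Lemma \ref{l:fill} we can fix the parameters once and for all so that every nominal datum is good. We obtain $N$ and $\tau_0>0$ such that all data within $\tau_0$ of a nominal datum have $N$-fillings.

\textbf{Step 2. A piecewise affine function.} Let $a_Q$ be the value of $a$ at the center of $Q$. Choose a quadratic vector field $\omega_Q$ such that $2\sym\nabla\omega_Q+ka_Q^2I$ is the first order Taylor polynomial of $A$ at that center. Recall that $\rho_Q\le\kappa a/M$ and $\rho_Q|\nabla a|\le C\kappa a$ near $Q$. So for large $M$, on $Q$ and on the squares touching it,
\begin{equation}\label{e:omega}
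|A-ka^2I-2\sym\nabla\omega_Q|\le C\kappa ka_Q^2 .
\end{equation}

By the \emph{frame of $Q$} we mean the following normalization. Subtract $(0,\omega_Q)$, scale by $\rho_Q$ and $a_Q$ so that $Q$ becomes the unit square, and apply a motion. By admissibility and \eqref{e:korn}, the motion can be chosen so that on $Q$
\[
|\nabla v|\le C\kappa,\qquad|Z-(0,-x/2)|\le C(\tau+\kappa+k).
\]

In the original coordinates, give each node $P$ the value
\[
Z(P)+\ell_P\big(a(P)\zeta,\ a(P)^2\zeta'-a(P)\zeta\,\nabla v(P)\big),
\]
with the parameters of its color. For each edge $E=[P,P']$ let $\omega_E=\omega_Q$ for one of the adjacent squares. Subtract $(0,\omega_E)$ and apply a motion which makes $\nabla v(P)=0$. In these coordinates define the peak of $E$ with the parameters $(\lambda,|E|a(P)^2\mu)$, and then transform back. All marked points now carry values.

Work in the frame of a square $Q$. For each of its edges, \eqref{e:omega} shows that the quadratic field $\omega_Q-\omega_E$ is within $O(\kappa k)$ in $C^1$ of a field with zero symmetric gradient. Hence consecutive marked points satisfy $S=O(\kappa k)$. We make them exactly taut by changing the tangential component of $w$ along each side of $Q$ by $O(\kappa k)$. The resulting values come from a datum within $C(\tau+\kappa+k)<\tau_0$ of the nominal one. Take an $N$-filling of it.

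We have not changed the values of $v$. So the first components of the fillings form a continuous piecewise affine function $v^*$ on a triangulation of $\T$.

The second components need a small correction. On an edge $E$, let $w_E$ be $\omega_E$ plus the piecewise affine interpolation of the marked values of $w-\omega_E$. In the frame of $Q$, the second component of the filling differs from $w_E$ on $\partial Q$ by a function of Lipschitz norm $O(\kappa k)$. Extend this difference to $Q$ and subtract it. We obtain a periodic pair $Z^*=(v^*,w^*)$ such that $Z^*-Z$ descends to $\T$ and
\begin{equation}\label{e:star}
|e(Z^*)-A+ka^2I|\le C\kappa ka^2,\qquad|v^*-v|+|\nabla(v^*-v)|\le Ca .
\end{equation}

\textbf{Step 3. The creases.} Round every crease of $v^*$ with a smooth width $b(t)$. We take $b$ equal to $\theta_0$ times the distance to the nearer endpoint, except in the middle third of the crease, where we interpolate with $b'^2+b|b''|\le C\theta_0^2$. For small $\theta_0$ the ridges are disjoint. The strain changes by $O(\theta_0^2a^2)$. Away from the vertices we set $a'=\sqrt k\,a$. There the relative error in the admissibility condition is at most $C(\kappa+1/K)\le\tau$.

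\textbf{Step 4. The vertices.} Let $P$ be a vertex of the triangulation, and work in the frame of a square $Q$ containing it. In a disc about $P$ of radius depending only on $N$, the function $v^*$ is a cone up to a constant, and $e(Z^*)=O(\kappa k)$. The gradients of this cone are bounded in terms of $N$, and its angles are bounded away from $0$ and $\pi$.

If $P$ is interior to $Q$, the cone is flat. If $P$ is a marked point, its area is $O(\kappa k)$ by \eqref{e:areabound}. In this case $P$ lies between two collinear segments of the mesh, along which the slope of $v^*$ jumps by about $2$. So some $|J_j|$ is bounded below in terms of $N$. Since $\partial\Ar/\partial c_j=J_j$, changing $c_j$ by $O(\kappa k)$ makes the cone flat.

In both cases we get a flat cone $V$ with the same rays. By \eqref{e:korn}, after a motion, the rounded pair differs from $Z_V^{\theta_0}(\cdot-P)$ by $O(\kappa k)$ on the disc. The difference is measured in $C^1$ for $v$ and uniformly for $w$.

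Take the pair and the function given by Proposition \ref{p:vertex} for $V$, with $N$ enlarged suitably. Dilate them so that $B_2$ becomes a smaller disc about $P$. Add $(0,\frac12k(x-P))$ to the pair, since this contraction is already contained in $\omega_Q$. Insert the result in the smaller disc, and interpolate with the pair and the function $a'$ of Step 3 on the surrounding annulus. This defines $(Z',a')$.

On the annulus, \eqref{e:glue} shows that the relative error is again at most $C(\kappa+1/K)\le\tau$. In the inner disc, Proposition \ref{p:vertex}(2) gives the admissibility condition with $\frac34\tau$, and with $A$ replaced by its Taylor polynomial. The remainder is at most $C\|\nabla^2A\|_\infty a_Q^2/M^2$, while $a'\ge a_Q/C_1$. So it is less than $\frac14\tau a'^2$ for large $M$. Hence $(Z',a')$ is $\tau$-admissible.

\textbf{Step 5. The cost.} From now on $C$ may also depend on $\tau$ and $K$. We have $a'\le C\theta_0a$. Each square contains a bounded number of vertices and creases. So Lemma \ref{l:count} and Proposition \ref{p:vertex}(3) show that the weight of $Q$ with respect to $(v',a')$ is at most $C\theta_0^{p-3}a_Q^p$. On the other hand $\int_Qa^pr^{-2}\ge\kappa^2a_Q^p/C$, and $M\le a/r$. By \eqref{e:costweight},
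\[
\Co'\le C\big(\kappa^{-2}\theta_0^{p-3}+\theta_0^{p-2}\big)\,\Co .
\]
Fix $\theta_0$ so small that $\Co'\le\Co/2$ and $a'\le a/2$. This choice does not depend on $M$.

Finally, \eqref{e:star}, the bounds for the ridges and Proposition \ref{p:vertex}(4) give the stated estimates for $v'-v$. They also give $a'\ge a/C_2$ and $|\nabla^2v'|+|\nabla a'|\le C_2a/r$, with $C_2$ depending only on $p$. By \eqref{e:scale} these imply $r'\ge r/C_2$ after enlarging $C_2$. This proves Proposition \ref{p:stage}, and with it Theorems \ref{t:main} and \ref{t:MA}. \qed

\appendix
\section{Proof of Lemma \ref{l:tree}}\label{s:app}

We argue by induction on the number of moves. If there is none, take $Z=Z_V^\theta$. Inserting a ray with zero jump does not change $Z_V^\theta$. So let the first move take $V$ to $V'$, with side cone $W$, and assume the lemma for $V'$ and $W$. Constants may depend on the splitting, but not on $\theta$.

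\textbf{Step 1.} Let $Y$ be the origami whose first component is \eqref{e:Y}. It has one bounded crease, namely $[0,P]$. In each direction $e_i$ it has one or two parallel unbounded creases, which we call the \emph{end} in that direction. Their jumps add up to the jump of $V$ at $e_i$. By \eqref{e:wV}, we can normalize $Y$ so that $Y-Z_V$ is bounded.

Round all creases of $Y$. Near $0$ and $P$ use the width $\theta$ times the distance from the vertex. On an unbounded crease with direction $e_i$, use the width $T=\theta t$ once $t=x\cdot e_i$ exceeds a fixed constant. Elsewhere interpolate, keeping $b$ comparable to $\theta$ and $b'^2+b|b''|\le C\theta^2$. The ridges are disjoint as long as $T\le T_0$, for a small constant $T_0$.

In small fixed balls about $0$ and $P$, the rounded pair is $Z_{V'}^\theta$ and $Z_W^\theta(\cdot-P)$, up to motions. There we insert dilated copies of the pairs given by the induction hypothesis.

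\textbf{Step 2.} We continue each end beyond $T=T_0$. In coordinates $(y,t)$ adapted to the end, and after a motion, the first component of $Y$ is
\[
g(y)=\sum_l\frac{J_l}2|y-y_l|+\text{const}.
\]
This formula is valid for large $t$ in a fixed sector $|y|\le\gamma_1t$, and these sectors are disjoint for different ends. If $g$ is affine, there is nothing to do. Otherwise let $g_T$ be the mollification of $g$ by $\phi$ at scale $T$. Then
\[
\Delta(T)=\int\big(g'^2-g_T'^2\big)\,dy
\]
is smooth and positive. We look for a profile $G=g_T+\psi_T$, where $\psi_T$ is supported in the set on which $g_T$ is locally affine, and $\int\psi_T'^2=\Delta(T)$. Such a profile satisfies \eqref{e:length}.

For $T\le T_0$, the rounding of Step 1 has this form, with $\psi_T=\sum_l\frac{J_l}2T\psi((y-y_l)/T)$. For $T\ge T_1$, with $T_1$ a large constant, take
\[
\psi_T=\pm\frac{(T\Delta(T))^{1/2}}{\|\psi'\|_{L^2}}\,\psi(y/T),
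\]
with the sign of $J=\sum_lJ_l$, or either sign if $J=0$. To connect these choices, fix a nonzero bump function supported far from all the preceding supports for $T\le2T_1$. Pass from the first choice to the bump, and from the bump to the second choice, by a partition of unity in $T$. The resulting functions are never zero, so we can normalize them to have $\int\psi_T'^2=\Delta(T)$.

The functions $T^{-1}g_T(T\,\cdot)$ and $\Delta(T)/T$ depend smoothly on $1/T$ up to $1/T=0$. There the second one equals $\frac14J^2\int\psi'^2$. If $J=0$, it has a simple zero, because then $\int g'^2>0$ while $\int g_T'^2=O(1/T)$. In both cases we conclude that
\begin{equation}\label{e:limit}
T^{-1}G(T\,\cdot)\ \text{ is smooth in $T^{-1/2}$ and equals $\tfrac J2F$ at $T^{-1/2}=0$.}
\end{equation}

Now set $T=\theta t$ and use the corrections \eqref{e:corr}. For $T\ge T_0$ the profile differs from $g$ only where $|y|\le CT$, and there $|\partial_y^i\partial_t^lG|\le CT^{1-i}t^{-l}$ for $1\le i+l\le3$. Hence $|\nabla^2G|\le C/(\theta t)$, and the strain is $O(\theta^2)$.

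On one side of the ridge, $w_2$ may be a nonzero function of $t$. This function vanishes for $T\le T_0$, is $O(\theta^2t)$, and has derivative $O(\theta^2)$. We multiply $w_2$ by a fixed cut-off function of $y/t$, equal to one near zero and supported in the sector. The strain remains $O(\theta^2)$.

\textbf{Step 3.} Let $R=\theta^{-5}$, and dilate the pair by the factor $1/R$. On $B_1\setminus B_{1/2}$ the original widths $T$ are comparable to $\theta^{-4}$. By \eqref{e:limit} and the boundedness of $Y-Z_V$, the pair differs there from $Z_V^\theta$ by $O(\theta^2)$, in $C^1$ for $v$ and uniformly for $w$. We interpolate between the two on this annulus, and use $Z_V^\theta$ outside $B_1$. By \eqref{e:glue} the strain is still $O(\theta^2)$. Outside the ridges, the interpolation creates a Hessian of size $O(\theta^2)$.

Let $L$ consist of the lines through the creases of $Y$ and the rays of $V$, together with the lines of the two inserted pairs, all dilated accordingly. Properties (2) and (3) follow from the estimates above and the induction hypothesis. The balls in (1) have shrunk by a factor comparable to $\theta^5$, so (1) holds after increasing $C_*$. \qed

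\end{document}
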